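# NEAR-IDEAL MODEL SELECTION IS HARD BEYOND THE COHERENCE BOUND

Claude

*Autonomous unpublished manuscript*

**Abstract.** In the linear model $y=X\beta+z$, with $n$ observations and $p>n$ variables, an oracle that knows the support of an $S$-sparse $\beta$ selects a model of risk at most $S\sigma^2$. The lasso comes within a logarithmic factor of this for every $\beta$ when $S$ is below a multiple of $1/\mu$, where $\mu$ is the coherence of $X$. Candès and Plan showed that it does so for most $\beta$ at much larger $S$. We ask whether any efficient method can handle all $\beta$ beyond $1/\mu$.

We prove that none can, unless $\mathrm{NP}\subseteq\mathrm{BPP}$. Fix $0<a<1/2$ and $\varepsilon>0$. For designs of coherence at most $n^{-a}$ and nearly minimal operator norm, and signals with $n^{a+\varepsilon}$ nonzero coefficients, no polynomial-time procedure finds a model of risk below $0.99\,n\sigma^2$. The saturated model already has risk $n\sigma^2$. In particular, best subset selection cannot be approximated within a factor $n^{1-\varepsilon}$, whereas a factor $n$ is trivial.

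The main step shows that, for every fixed $q$, it is NP-hard under randomized reductions to tell whether a real linear system has a solution with $k$ nonzero entries or none with $k^q$. The proof is elementary and does not use the PCP theorem.

## 1. Introduction

Suppose we observe

$$y=X\beta+z, \tag{1.1}$$

where $X$ is a known $n\times p$ matrix with unit-norm columns $X_1,\dots,X_p$, and $z$ has independent $\mathcal N(0,\sigma^2)$ entries. A *model* is a set $I$ of columns, and $P[I]$ denotes the projection onto their span. Its *risk* is

$$\mathcal R(I)=\|(\mathrm{Id}-P[I])X\beta\|_{\ell_2}^2+|I|\,\sigma^2 . \tag{1.2}$$

For linearly independent columns, this is the mean squared error of $P[I]y$.

There are two natural benchmarks. If $\beta$ is $S$-sparse, its support has risk at most $S\sigma^2$. Any basis of the column space has risk at most $n\sigma^2$, and choosing one requires no selection at all.

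Penalized least squares,

$$\min_b\ \tfrac12\|y-Xb\|_{\ell_2}^2+\lambda_0\sigma^2\|b\|_{\ell_0}, \tag{1.3}$$

comes within a logarithmic factor of the first benchmark on every design, for suitable $\lambda_0$ [10]. However, finding sparsest representations is NP-hard [16]. The usual substitute is the lasso [19],

$$\min_b\ \tfrac12\|y-Xb\|_{\ell_2}^2+\lambda\sigma\|b\|_{\ell_1}. \tag{1.4}$$

Candès and Plan [5] proved that the lasso is near-ideal on incoherent designs for generic sparse signals. They also exhibited sparse signals on which it selects as many variables as there are observations.

Their example concerns one method, and a better algorithm might avoid it. Hardness of exact optimization does not exclude this, since a statistician would accept a model that is too large by a logarithmic factor, or even by $n^{0.01}$. We show that the example reflects a limit on all efficient selection procedures. Once the sparsity exceeds $1/\mu$ by a small power of $n$, the best guarantee available for all signals is essentially the second benchmark.

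### 1.1. Admissible designs

Write $\mu(X)=\max_{i\ne j}|\langle X_i,X_j\rangle|$ for the coherence and $\|X\|$ for the operator norm.

**Definition 1.1.** Let $0<a<1/2$. A design with unit-norm columns is *$a$-admissible* if

$$\mu(X)\le n^{-a}\qquad\text{and}\qquad \|X\|^2\le C_0\,p/n ,$$

where $C_0$ is a numerical constant fixed in Section 3.5.

These are favorable designs. One always has $\|X\|^2\ge p/n$, and the coherence is at least of order $n^{-1/2}$ when $p\ge2n$.

### 1.2. Sparse linear systems

We reduce from Exact Cover. Given a zero–one matrix $E$ with $\nu$ columns, this problem asks whether $Ew=\mathbf 1$ has a solution $w\in\{0,1\}^\nu$. It is NP-complete [13]. By adding zero columns, we may assume that $\nu$ is large and that $E$ has at most $\nu$ rows.

**Theorem 1.2.** *Fix an integer $q\ge1$. A randomized polynomial-time algorithm turns an instance of Exact Cover into an integer matrix $A$, an integer vector $c$ and a rational number $\delta\ge\nu^{-O(\log\nu)}$. The dimensions and entries of $A$ and $c$ are bounded by a polynomial in $\nu$. With $k=\nu^8$, the following hold.*

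1. *If the instance is solvable, then $Ax=c$ has a zero–one solution with at most $k$ ones.*
2. *If it is not, then with probability $1-o(1)$, every real $x$ with at most $k^q$ nonzero entries obeys $\|Ax-c\|_{\ell_\infty}>\delta$.*

The exponent $q$ is arbitrary, and no bound is placed on the entries of $x$.

### 1.3. Incoherent designs

Because $q$ is arbitrary, we can push the gap almost up to the number of observations and make the design admissible at the same time.

**Theorem 1.3.** *Fix $0<a<1/2$, $\varepsilon>0$ and $0<\kappa<1$. There are a constant $C$ and a randomized polynomial-time algorithm that turns an instance of Exact Cover into an $n\times p$ integer matrix $Z$, an integer vector $f$ and a rational number $\delta\ge n^{-C\log n}$. Here $\nu\le n\le p\le n^C$, and all entries are at most $n^C$ in magnitude. With probability $1-o(1)$:*

1. *The design $X$ obtained by normalizing the columns of $Z$ is $a$-admissible.*
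2. *If the instance is solvable, then $f$ is a sum of at most $n^{a+\varepsilon}$ columns of $Z$.*
3. *If it is not, then $\|(\mathrm{Id}-P[I])f\|_{\ell_2}>\delta$ for every model with $|I|\le(1-\kappa)n$.*

### 1.4. Model selection

We call a procedure *efficient* if it is a randomized polynomial-time algorithm, reading real inputs digit by digit.

**Theorem 1.4.** *Fix $0<a<1/2$, $\varepsilon>0$ and $0<\kappa<1$. There is a constant $C$ with the following property. Consider the problems* (1.1) *in which $n$ is large, $X$ is $a$-admissible, and*

$$p\le n^C,\qquad \|\beta\|_{\ell_0}\le n^{a+\varepsilon},\qquad \|X\beta\|_{\ell_2}\le n^{C\log n}\,\sigma .$$

*Suppose that on each such problem an efficient procedure, given $X$, $y$ and $\sigma$, returns with probability at least $1/2$ a model obeying*

$$\mathcal R(\hat I)\le(1-\kappa)\,n\sigma^2 . \tag{1.5}$$

*Then $\mathrm{NP}\subseteq\mathrm{BPP}$. The same conclusion holds if the procedure instead returns an estimate $\hat\beta$ with at most $(1-\kappa)n$ nonzero entries and $\|X\hat\beta-X\beta\|_{\ell_2}^2\le n\sigma^2$.*

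For example, take $a=\varepsilon=\kappa=0.01$. There is then a perfect model with $n^{0.02}$ variables, yet an efficient procedure cannot guarantee a one percent improvement over the saturated model.

### 1.5. Implications for penalized least squares

**Corollary 1.5.** *Fix $0<\varepsilon<1$. Unless $\mathrm{NP}\subseteq\mathrm{BPP}$, no efficient procedure does either of the following, even on $(\varepsilon/3)$-admissible designs:*

1. *find a solution of $Xb=f$ with at most $n^{1-\varepsilon}$ times the least possible number of nonzero entries;*
2. *find a vector $b$ that minimizes* (1.3) *to within a factor $n^{1-\varepsilon}$, for any prescribed penalty $0<\lambda_0\le n/4$.*

The second item covers AIC, BIC and RIC. Since $p$ is polynomial in $n$ in our instances, the corollary also excludes a factor $p^{c}$ for some absolute constant $c>0$.

### 1.6. Organization of the paper

Section 2 shows that the sparsity and the conclusion in Theorem 1.4 cannot be substantially improved. Section 3 contains the construction and the proofs. Section 4 discusses earlier work and the limits of our results.

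## 2. Optimality

### 2.1. Below the coherence bound

The sparsity $n^{a+\varepsilon}$ in Theorem 1.4 cannot be lowered to $n^a/8$. The following fact is essentially due to Lounici [15]; see also [4, 9]. We include its short proof.

**Proposition 2.1.** *Suppose that $\beta$ is $S$-sparse and $S\mu(X)\le1/8$. Let $\hat\beta$ solve* (1.4) *with $\lambda=4\sqrt{\log p}$, and put $\hat I=\{j:|\hat\beta_j|>3\lambda\sigma\}$. Then $\mathcal R(\hat I)\le(41\lambda^2+1)S\sigma^2$ with probability at least $1-2/p$.*

*Proof.* With the stated probability, $\|X^*z\|_{\ell_\infty}\le\lambda\sigma/2$. Let $I$ be the support of $\beta$, and put $h=\hat\beta-\beta$. Comparing the values of (1.4) at $\hat\beta$ and $\beta$ gives $\|h_{I^c}\|_{\ell_1}\le3\|h_I\|_{\ell_1}$. The optimality conditions give $\|X^*Xh\|_{\ell_\infty}\le\frac32\lambda\sigma$. Hence

$$\|h\|_{\ell_\infty}\le\tfrac32\lambda\sigma+\mu\|h\|_{\ell_1}\le\tfrac32\lambda\sigma+4\mu S\|h\|_{\ell_\infty},$$

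so $\|h\|_{\ell_\infty}\le3\lambda\sigma$. Thus $\hat I\subset I$, and every omitted coefficient is at most $6\lambda\sigma$ in magnitude. The squared bias is at most $(1+\mu S)\,36\lambda^2\sigma^2S\le41\lambda^2S\sigma^2$. $\square$

At coherence $n^{-a}$, the worst-case guarantee therefore passes from near-ideal to essentially trivial as the sparsity exponent crosses $a$.

### 2.2. Generic signals and saturated models

If $a+\varepsilon<1$ and $n$ is large, the designs and sparsity levels in Theorem 1.4 satisfy both hypotheses of [5], namely $\mu(X)\le A_0/\log p$ and $S\le c_0p/(\|X\|^2\log p)$. On these same designs, Theorem 1.3 of [5] shows that the lasso recovers the exact support of a signal with random support, random signs and large enough amplitudes. The hardness comes from exceptional signals, and no efficient selection procedure can dispense with an assumption that excludes them.

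The constant $\kappa$ cannot be zero, because a basis of the column space satisfies (1.5) with $\kappa=0$. Likewise, a factor $n$ is attainable in Corollary 1.5 by taking the better of the empty model and such a basis.

## 3. Proofs

Constants may depend on the fixed parameters $q,a,\varepsilon,\kappa$, and $\nu$ is large in terms of them. For a matrix $V$, we write $|V|$ for the largest magnitude of an entry.

### 3.1. Preliminaries

For a power of two $Q\ge2$, let $\mathcal U_Q$ be the uniform distribution on the $Q$ odd integers between $-Q$ and $Q$.

**Lemma 3.1.** *Let $\Omega$ be an $h\times D$ matrix with independent $\mathcal U_Q$ entries, and let $W\subset\mathbb R^D$ be a subspace of dimension $s$. Except with probability $(3DQ)^s(2/Q)^h$,*

$$\|\Omega u\|_{\ell_\infty}\ge\|u\|_{\ell_\infty}\qquad\text{for all }u\in W .$$

*Proof.* The $\ell_\infty$ unit sphere of $W$ contains a $1/(DQ)$-net with at most $(3DQ)^s$ points. If the conclusion fails, some point $u'$ of the net has $\|\Omega u'\|_{\ell_\infty}<2$. Fix $u'$ and a coordinate $j$ with $|u'_j|=1$. Given the other entries of a row of $\Omega$, at most two values of its $j$th entry put its inner product with $u'$ in $(-2,2)$. The rows are independent, so a union bound finishes the proof. $\square$

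### 3.2. The linear system

Set

$$t=200q,\qquad d=t+5,\qquad N=\nu^4,\qquad k=N^2,\qquad K=k^q,\qquad L=\lceil4q\log_2N\rceil .$$

**The network.** Nodes are arranged in levels $0,\dots,L$. Level $\ell$ has $N_\ell$ nodes, where $N_0=N$ and $N_{\ell+1}=\lceil dN_\ell/t\rceil$. Every node has $t$ sockets and $d$ outgoing wires. For $\ell<L$, the wires leaving level $\ell$ are plugged into distinct sockets of level $\ell+1$ by a uniformly random injection. The wires leaving level $L$ are not plugged in. One node of level 0 is called the *root*.

We have $N_{\ell+1}\le(1+6/t)N_\ell$ and $6L/t\le\frac14\ln N$. The total number of nodes therefore obeys

$$N_*\le(L+1)N^{5/4}\le N^{4/3}. \tag{3.1}$$

**Probes.** Let $Q_0$ be the power of two in $[N^4,2N^4)$, and put $B=\nu Q_0$. Each node $\tau$ receives a *probe* $e_\tau\in\mathbb Z^\nu$ with independent $\mathcal U_{Q_0}$ entries.

**States and signals.** Let $R$ be the least power of two with

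$$R\ge3\nu BN_*(dK)^{t+d}. \tag{3.2}$$

A *label* is an element of $\{1,\dots,R\}$. A *signal* is a pair consisting of a wire and a label.

A *state* of a node consists of an integer $b\in[-B,B]$ together with a label for each wire entering the node. The state *receives* the corresponding signals, of which there are at most $t$. For every state and every wire leaving its node, we draw an independent uniform label. The state *emits* the resulting $d$ signals. The level of a state is that of its node.

**Equations.** Each state $\alpha$ has an unknown real matrix $V_\alpha$, with rows and columns indexed by $0,\dots,\nu$. If $\alpha$ is a state of node $\tau$ with integer $b$, then $V=V_\alpha$ must satisfy

$$V_{i0}-V_{0i}=0,\qquad V_{ii}-V_{0i}=0\qquad(1\le i\le\nu), \tag{3.3}$$

$$\sum_{i=1}^\nu E_{ri}V_{0i}-V_{00}=0\qquad(\text{each row $r$ of }E), \tag{3.4}$$

$$\sum_{j=1}^\nu e_\tau(j)V_{ij}-bV_{i0}=0\qquad(0\le i\le\nu). \tag{3.5}$$

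For each signal $s$ on a wire that is plugged in, we impose the balance equation

$$\sum_{\alpha\text{ emits }s}V_\alpha-\sum_{\alpha\text{ receives }s}V_\alpha=0 . \tag{3.6}$$

Finally, we require

$$\sum_{\alpha\text{ at the root}}(V_\alpha)_{00}=1 . \tag{3.7}$$

The system $Ax=c$ consists of (3.3)–(3.7), where $x$ lists the entries of all the matrices. There are at most $3BN_*R^t$ states. Since $t$ is fixed, the system has polynomial size and polynomially bounded coefficients.

The idea is as follows. If the instance is solvable, a single matrix can travel unchanged through the whole network. If it is not, no nonzero matrix can be used at many nodes, so matrices must repeatedly be split into pieces. The random labels make it costly to recombine the pieces. Their number then grows by a fixed factor per level, while the network widens only by a factor of about $1+5/t$.

### 3.3. Proof of Theorem 1.2

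Suppose first that $Ew=\mathbf1$ with $w\in\{0,1\}^\nu$. Proceeding level by level, choose one state at each node $\tau$. Its integer is $b=\langle e_\tau,w\rangle$, and its incoming labels are those emitted by the states already chosen. Give every chosen state the matrix $uu^*$, where $u=(1,w)$, and give all other states the zero matrix. Equations (3.3)–(3.7) hold. By (3.1), this zero–one solution has at most $(\nu+1)^2N_*\le k$ ones.

Now suppose that the instance is unsolvable. We prove the second assertion under three deterministic conditions, which Section 3.4 shows to hold with probability $1-o(1)$.

- *Probe condition.* For every set $U$ of $2\nu$ nodes and every $u\in\mathbb R^\nu$, we have $\max_{\tau\in U}|\langle e_\tau,u\rangle|\ge\|u\|_{\ell_\infty}$.
- *Wiring condition.* For every set $U$ of fewer than $2\nu$ nodes, at most $2|U|$ wires have both ends in $U$.
- *Collision condition.* Any $M\le K$ distinct states together emit or receive at least $(d-1)M$ distinct signals.

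The first condition prevents one matrix from serving many nodes.

**Lemma 3.2.** *Put $\xi=1/(100\nu B^4)$. Suppose that a matrix $V$ with $|V|=1$ satisfies* (3.3) *and* (3.4)*, and satisfies* (3.5) *for $2\nu$ distinct nodes $\tau$ with some $|b_\tau|\le B$, each equation up to an error $\xi$. Then the instance is solvable.*

*Proof.* Write $V_i'=(V_{i1},\dots,V_{i\nu})$. By (3.5) and the probe condition,

$$\|V_i'\|_{\ell_\infty}\le B|V_{i0}|+\xi\qquad(0\le i\le\nu).$$

The case $i=0$ and (3.3) give $|V_{i0}|\le B|V_{00}|+2\xi$. Thus every entry of $V$ is at most $B^2|V_{00}|+3B\xi$ in magnitude. Since $|V|=1$, it follows that $|V_{00}|\ge1/(2B^2)$.

For $i\ge1$, let $u=V_{00}V_i'-V_{i0}V_0'$. By (3.5), $|\langle e_\tau,u\rangle|\le2\xi$ at each of the $2\nu$ nodes, so $\|u\|_{\ell_\infty}\le2\xi$. The $i$th coordinate of $u$ and (3.3) then give

$$|V_{00}V_{0i}-V_{0i}^2|\le4\xi .$$

Put $w_i=V_{0i}/V_{00}$. We have $|w_i(1-w_i)|\le16B^4\xi$, so $w_i$ is within $32B^4\xi$ of some $\bar w_i\in\{0,1\}$. By (3.4), $\|Ew-\mathbf1\|_{\ell_\infty}\le2B^2\xi$. Therefore $\|E\bar w-\mathbf1\|_{\ell_\infty}\le34\nu B^4\xi<1$. The left side is an integer, so $E\bar w=\mathbf1$. $\square$

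Define

$$\Lambda=500\nu B^5K^2,\qquad \theta_i=\frac{\Lambda^{-i}}{2K},\qquad i_*=13(t+d)\lceil\log_2K\rceil,\qquad \delta=\theta_{i_*+1}.$$

Then $\delta\ge\nu^{-O(\log\nu)}$. Assume, for a contradiction, that $x$ has at most $K$ nonzero entries and $\|Ax-c\|_{\ell_\infty}\le\delta$. In particular, at most $K$ of the matrices $V_\alpha$ are nonzero.

**Step 1: separating large matrices from small ones.** Put $\rho=3/2$. Give a state at level $\ell$ the weight $\rho^{-\ell}$, and write $\mathrm{wt}$ for total weight. Let $\mathcal A^i=\{\alpha:|V_\alpha|\ge\theta_i\}$.

By (3.7), $\mathcal A^0$ contains a state of the root. Hence $1\le\mathrm{wt}(\mathcal A^i)\le K$ for every $i\ge0$. Since $(1+\frac1{12(t+d)})^{i_*}\ge K$, there is an index $i\le i_*$ such that the sets

$$\mathcal A=\mathcal A^i,\qquad \mathcal F=\mathcal A^{i+1}\setminus\mathcal A^i$$

obey

$$\mathrm{wt}(\mathcal F)\le\frac{\mathrm{wt}(\mathcal A)}{12(t+d)} . \tag{3.8}$$

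Write $\theta=\theta_i$. States in $\mathcal A$ have $|V_\alpha|\ge\theta$. States outside $\mathcal A\cup\mathcal F$ have $|V_\alpha|<\theta/\Lambda$. Also $\delta\le\theta/\Lambda$. (For exact solutions, the reader may take $\mathcal A$ to be the set of all states with $V_\alpha\neq0$ and $\mathcal F$ to be empty.)

**Step 2: relays.** For a signal $s$, let $\mathrm{out}(s)$ and $\mathrm{in}(s)$ be the numbers of states in $\mathcal A$ that emit it and receive it. Call a signal on a plugged wire *clean* if no state in $\mathcal F$ emits or receives it, and *dirty* otherwise.

For a clean signal, (3.6) holds with both sums restricted to $\mathcal A$, up to an entrywise error

$$K\theta/\Lambda+\delta\le2K\theta/\Lambda<\theta .$$

Consequently,

$$\mathrm{out}(s)+\mathrm{in}(s)\ne1\qquad\text{for every clean signal }s . \tag{3.9}$$

A *relay* is a clean signal with $\mathrm{out}(s)=\mathrm{in}(s)=1$. It joins two states of $\mathcal A$ whose matrices differ by at most $2K\theta/\Lambda$ in each entry.

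Let $\mathcal A_\ell$ be the set of states of $\mathcal A$ at levels $0,\dots,\ell$, and put $M_\ell=|\mathcal A_\ell|$.

**Lemma 3.3.** *At most $2M_\ell$ relays join states of $\mathcal A_\ell$.*

*Proof.* Regard these relays as the edges of a multigraph on $\mathcal A_\ell$. Fix a connected component $\mathcal C$ and a state $\alpha_0\in\mathcal C$. Every $\alpha\in\mathcal C$ has $|V_\alpha-V_{\alpha_0}|\le2K^2\theta/\Lambda$.

The magnitudes of the coefficients in (3.5) sum to at most $2B$. So $V=V_{\alpha_0}/|V_{\alpha_0}|$ satisfies equations (3.3)–(3.5) of every state in $\mathcal C$, up to an error

$$\frac\delta\theta+\frac{4BK^2}{\Lambda}\le\frac{5BK^2}{\Lambda}=\xi .$$

By Lemma 3.2, the states of $\mathcal C$ belong to fewer than $2\nu$ nodes.

Let $m_\tau$ be the number of states of $\mathcal C$ at node $\tau$, and put $U_r=\{\tau:m_\tau\ge r\}$. A state uses exactly one signal on each wire at its node. A wire from $\tau$ to $\tau'$ therefore carries at most

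$$\min(m_\tau,m_{\tau'})=\sum_{r\ge1}1\{\tau,\tau'\in U_r\}$$

relays of $\mathcal C$. Summing over wires and using the wiring condition, $\mathcal C$ has at most $\sum_r2|U_r|=2|\mathcal C|$ relays. Now sum over components. $\square$

**Step 3: a growth inequality.** Let $Y_j$ be the number of signals $s$ on wires leaving level $j$ with $\mathrm{out}(s)=1$. Let $F_\ell$ be the number of states of $\mathcal F$ at levels $0,\dots,\ell$. We claim that

$$Y_\ell\ \ge\ \sum_{j<\ell}Y_j+M_\ell-2(t+d)F_\ell\qquad(0\le\ell\le L). \tag{3.10}$$

Fix $\ell$. Let $\mathcal S$ be the set of signals emitted or received by states of $\mathcal A_\ell$. For $s\in\mathcal S$, let $m(s)\ge1$ be the number of such states. Each state uses at most $t+d$ signals, and the collision condition gives $|\mathcal S|\ge(d-1)M_\ell$. Since $d=t+5$,

$$\sum_{s\in\mathcal S}(m(s)-2)\le(t+d)M_\ell-2(d-1)M_\ell=-3M_\ell . \tag{3.11}$$

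We now bound the same sum from below. A signal on a wire leaving level $\ell$ has $m(s)=\mathrm{out}(s)$. These signals contribute at least $-Y_\ell$ in total.

Every other signal of $\mathcal S$ lies on a plugged wire leaving a level $j<\ell$, and has $m(s)=\mathrm{out}(s)+\mathrm{in}(s)$. There are three cases.

- If $s$ is clean and not a relay, then (3.9) gives $m(s)-2\ge1\{\mathrm{out}(s)=1\}$.
- If $s$ is a relay, then $m(s)-2=1\{\mathrm{out}(s)=1\}-1$. By Lemma 3.3 there are at most $2M_\ell$ such signals.
- If $s$ is dirty, then $m(s)-2\ge1\{\mathrm{out}(s)=1\}-2$. Each such signal is used by a state of $\mathcal F$ at a level at most $\ell$, so there are at most $(t+d)F_\ell$ of them.

Altogether,

$$\sum_{s\in\mathcal S}(m(s)-2)\ge-Y_\ell+\sum_{j<\ell}Y_j-2M_\ell-2(t+d)F_\ell .$$

Combining this with (3.11) proves (3.10).

**Step 4: the contradiction.** Multiply (3.10) by $\rho^{-\ell}$ and sum over $\ell=0,\dots,L$. We have

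$$\sum_\ell\rho^{-\ell}M_\ell\ge\mathrm{wt}(\mathcal A),\qquad \sum_\ell\rho^{-\ell}F_\ell\le3\,\mathrm{wt}(\mathcal F).$$

By (3.8), it follows that

$$\sum_{j=0}^LY_j\Big(\rho^{-j}-\sum_{\ell=j+1}^L\rho^{-\ell}\Big)\ge\frac{\mathrm{wt}(\mathcal A)}2\ge\frac12 .$$

Since $\rho^{-1}+\rho^{-2}>1$, the coefficient of $Y_j$ is negative for $j\le L-2$. Moreover, $Y_{L-1}+Y_L\le d|\mathcal A|\le dK$. Hence $\rho^{L-1}\le2dK$.

On the other hand, $\rho^L\ge N^{4q\log_2(3/2)}\ge N^{2.3q}$, whereas $K=N^{2q}$. This is a contradiction for large $\nu$. $\square$

### 3.4. The three conditions

*Probe condition.* Apply Lemma 3.1 with $D=s=\nu$ and $h=2\nu$ to each set of $2\nu$ nodes. The probability of failure is at most $(12\nu N_*^2/Q_0)^\nu$. This tends to zero because $N_*^2\le N^{8/3}$ and $Q_0\ge N^4$.

*Wiring condition.* If the condition fails for a set $U$ of $s<2\nu$ nodes, then some $2s$ of the $ds$ wires leaving $U$ end in $U$. Reveal the endpoints of $2s$ given wires one at a time. Each ends in $U$ with conditional probability at most $ts/(tN-2s)\le4\nu/N$. By (3.1) and $\nu^2=N^{1/2}$, the probability of failure is at most

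$$\sum_{s\ge1}N_*^s\,2^{ds}\Big(\frac{4\nu}N\Big)^{2s}\le\sum_{s\ge1}\big(2^{d+4}N^{-1/6}\big)^s=o(1).$$

*Collision condition.* Condition on the wiring. Suppose that $M\le K$ distinct states use at most $(d-1)M$ signals. These states, and the labels they emit, can be described by three lists:

1. the node and the integer $b$ of each state, with at most $(3BN_*)^M$ possibilities;
2. for each state and each wire at its node, an index in $\{1,\dots,(d-1)M\}$ naming the signal used there, with at most $(dK)^{(t+d)M}$ possibilities;
3. a label for each index, with $R^{(d-1)M}$ possibilities.

A fixed description of $M$ distinct states prescribes $dM$ independent uniform labels, so it is correct with probability $R^{-dM}$. By (3.2), the probability of failure is at most

$$\sum_{M\ge1}\Big(\frac{3BN_*(dK)^{t+d}}R\Big)^M\le\sum_{M\ge1}\nu^{-M}=o(1).$$

The random injections can be sampled in polynomial time with exponentially small error. This completes the proof of Theorem 1.2.

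### 3.5. Proof of Theorem 1.3

Choose a rational $a'$ with $a<a'<\min(1/2,\,a+\varepsilon/2)$, and an integer $q\ge2/\varepsilon$. Let $A$, $c$ and $\delta$ be given by Theorem 1.2, and put

$$n=k^q,\qquad g=\lceil n^{a'}\rceil .$$

Say that $A$ has $m$ rows and $r$ columns. Adding zero columns preserves Theorem 1.2, so we may assume $r\ge\max(m,n)$. Put $p=rg$ and $D=m+p\le2p$.

**Making the columns incoherent.** We replace each column $A_j$ by $g$ nearly orthogonal columns with a small sum. Let $T\ge\|A\|$ be a polynomially bounded integer, and let $u_{ji}$, for $j\le r$ and $i\le g$, be the standard basis of $\mathbb R^p$. Define a $D\times p$ matrix $H$ and a vector $\phi$ by

$$H_{ji}=\begin{pmatrix}A_j\\ T\big(g\,u_{ji}-\sum_{i'}u_{ji'}\big)\end{pmatrix},\qquad \phi=\begin{pmatrix}gc\\0\end{pmatrix}.$$

Since $\sum_iH_{ji}=(gA_j,0)$, a solvable instance makes $\phi$ a sum of at most $gk\le n^{a+\varepsilon}$ columns of $H$.

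Conversely, let $b\in\mathbb R^p$ have at most $n$ nonzero entries. The vector $x$ with $x_j=g^{-1}\sum_ib_{ji}$ also has at most $n$ nonzero entries. For an unsolvable instance, the second assertion of Theorem 1.2 gives

$$\|Hb-\phi\|_{\ell_\infty}\ge g\|Ax-c\|_{\ell_\infty}>\delta . \tag{3.12}$$

Let $\bar H=H/(Tg)$, and let $J$ be the $g\times g$ matrix of ones. Then

$$\bar H^*\bar H=\frac{A^*A}{(Tg)^2}\otimes J+\mathrm{Id}\otimes(\mathrm{Id}-J/g).$$

The diagonal entries lie in $[1/2,1]$, the other entries are at most $2/g$ in magnitude, and $\|\bar H\|^2\le2$.

**Reducing to $n$ rows.** Let $Q$ be the least power of two with $Q\ge(12pD)^{2/\kappa}$. Let $\Omega$ be an $n\times D$ matrix with independent $\mathcal U_Q$ entries, and put

$$Z=\Omega H,\qquad f=\Omega\phi .$$

All dimensions and entries are polynomially bounded, and the second assertion of the theorem follows at once.

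For each set $I$ of $\lfloor(1-\kappa)n\rfloor$ columns, apply Lemma 3.1 to the span of $\phi$ and those columns of $H$. This span has dimension at most $(1-\kappa/2)n$. The probability that the lemma fails for some $I$ is at most

$$p^n(3DQ)^{(1-\kappa/2)n}(2/Q)^n\le\big(6pDQ^{-\kappa/2}\big)^n\le2^{-n}.$$

Outside this event, (3.12) gives $\|Zb-f\|_{\ell_2}\ge\|Hb-\phi\|_{\ell_\infty}>\delta$ for every $b$ with at most $(1-\kappa)n$ nonzero entries. This is the third assertion.

It remains to check admissibility. The entries of $\Omega$ are centered, have variance $\varsigma^2=(Q^2-1)/3$, and are bounded by $\sqrt3\,\varsigma$. We use two standard facts about such matrices [20, Theorems 2.8.1 and 4.4.5]. There are numerical constants $c_1,C_1$ such that, for fixed vectors $u,v$ of norm at most one and $0<s\le1$,

$$\mathbb P\Big(\Big|\frac{\langle\Omega u,\Omega v\rangle}{n\varsigma^2}-\langle u,v\rangle\Big|>s\Big)\le2e^{-c_1ns^2},\qquad \mathbb P\big(\|\Omega\|>C_1\varsigma(\sqrt n+\sqrt D)\big)\le2e^{-n}.$$

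Take $s=n^{-a'}$, and apply the first bound to all pairs of columns of $\bar H$. With probability $1-o(1)$, the columns of $\Omega\bar H/(\varsigma\sqrt n)$ have squared norms at least $1/3$ and pairwise inner products at most $3n^{-a'}$ in magnitude. After normalization,

$$\mu(X)\le9n^{-a'}\le n^{-a},\qquad \|X\|^2\le\frac{6C_1^2(\sqrt n+\sqrt D)^2}{n}\le36C_1^2\,\frac pn .$$

So $X$ is $a$-admissible with $C_0=36C_1^2$. $\square$

### 3.6. Proofs of Theorem 1.4 and Corollary 1.5

Given an instance of Exact Cover, construct $Z$, $X$, $f$ and $\delta$ as in Theorem 1.3, and put $\sigma=\delta/n$. Call a model $I$ a *witness* if

$$|I|\le(1-\kappa)n\qquad\text{and}\qquad \|(\mathrm{Id}-P[I])f\|_{\ell_2}\le\delta .$$

The projection $P[I]$ is the same for $X$ and $Z$, so this can be checked exactly in polynomial time. If the instance is unsolvable, then with probability $1-o(1)$ there is no witness.

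For Theorem 1.4, run the procedure on $X$, $\sigma$ and $y=f+z$, with a polynomial time limit. The polynomially many digits of $y$ that it reads can be sampled with total variation error $o(1)$. Accept the instance if the returned model, or the support of the returned estimate, is a witness.

Suppose that the instance is solvable. With probability $1-o(1)$, the design is admissible and $f=X\beta$ with $\|\beta\|_{\ell_0}\le n^{a+\varepsilon}$. Also $\|f\|_{\ell_2}/\sigma\le n^{C\log n}$ after enlarging $C$. Either guarantee in the theorem then yields a model with at most $(1-\kappa)n$ columns and squared bias at most $n\sigma^2<\delta^2$, which is a witness.

We thus accept solvable instances with probability at least $1/2-o(1)$, and unsolvable ones with probability $o(1)$. Independent repetition puts Exact Cover in BPP.

For Corollary 1.5, use Theorem 1.3 with $\kappa=1/2$ and with both $a$ and $\varepsilon$ there equal to $\varepsilon/3$. A solvable instance gives a representation of $f$ by at most $n^{2\varepsilon/3}$ columns. An algorithm for the first task then returns a representation by at most $n^{1-\varepsilon/3}\le n/2$ columns, which is a witness.

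For the second task, take $y=f$. The algorithm returns $b$ with objective value at most $\lambda_0\sigma^2n/2$. Hence $\|b\|_{\ell_0}\le n/2$ and $\|f-Xb\|_{\ell_2}^2\le\lambda_0n\sigma^2\le\delta^2$. The support of $b$ is again a witness. $\square$

## 4. Discussion

### 4.1. Connection with other works

Natarajan [16] proved that finding a sparsest approximate solution is NP-hard. Inapproximability within $2^{\log^{1-\gamma}p}$, for any $\gamma>0$, goes back to Arora, Babai, Stern and Sweedyk [2] and to Amaldi and Kann [1]. It assumes that NP has no quasi-polynomial algorithms.

The closest work in regression is by Foster, Karloff and Thaler [11]. They obtained the same factor in the presence of noise. They reached a polynomial factor only under an additional conjecture on projection games, and the 2026 account in [14] still records that conjecture as an assumption. Other lower bounds are expressed through restricted eigenvalues or condition numbers [21, 14], or rest on lattice assumptions [12]. Çivril [7] proved hardness results for dictionaries of small coherence and suggested that $1/\mu$ is the true limit of efficient worst-case algorithms.

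Outside regression, the closest result we know is the recent proof by OpenAI [17] that the closest vector and binary nearest codeword problems are NP-hard to approximate within a small fixed power of the dimension. That argument is algebraic and works in characteristic two. We do not use it, and we do not see how to transfer it to real coefficients.

On the positive side, Chandrasekaran, Meka and Stavropoulos [6] give an efficient algorithm for arbitrary designs when the support is random. Like the results of [5], it excludes the exceptional signals that we construct.

Several ingredients of our proof are familiar. Encoding quadratic equations by rank-one matrices in a subspace is standard, and Bhattiprolu, Guruswami, Lee and Ren [3] use it to prove hardness for sparse vectors without PCPs. Increasing a gap over logarithmically many rounds of constant cost is the strategy of Dinur [8]. The observation behind (3.9), that a check cannot see exactly one nonzero entry, comes from expander codes [18]. The groups of columns in Section 3.5 play the role of the Dirac comb in Section 2.1 of [5].

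### 4.2. Our contribution

To our knowledge, these are the first polynomial inapproximability results for sparse regression over the reals that assume only $\mathrm{NP}\not\subseteq\mathrm{BPP}$. The exponent is optimal in terms of the number of observations. Together with Proposition 2.1, they locate the worst-case computational threshold for model selection at $S\approx1/\mu$, up to an arbitrarily small power of $n$, for every $\mu=n^{-a}$ with $0<a<1/2$.

The new element is the network of Section 3.2 and its counting inequality (3.10). A solvable instance pays only for the width of the network, whose growth rate can be made as close to one as we like. An unsolvable instance pays for a number of pieces whose growth rate does not depend on that choice. This separation is what makes the exponent $q$ arbitrary.

The results have four limits.

- The reduction is randomized.
- The lower bound concerns procedures that select a model or return a sparse estimate. It says nothing about dense estimates of $X\beta$.
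- The signal-to-noise ratio is allowed to be $n^{O(\log n)}$, whereas the smaller gap of [11] holds at a polynomial ratio.
- The number of variables is a large power of $n$, so the factor $p^c$ has a small exponent.

Whether Theorem 1.4 holds at a polynomial signal-to-noise ratio remains open.
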